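\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Positive $L$-data of non-integral degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Booker classified the positive $L$-data of degree less than $\frac53$,
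and Oliver extended the classification to degree less than $2$. We show
that every real number $d\ge\frac{13}5$ is the degree of a continuum of
positive $L$-data. The same holds for every $d>2$ under a hypothesis on
almost primes in short intervals that follows from Cram\'er's conjecture.
In that case the set of degrees is exactly $\{0,1\}\cup[2,\infty)$.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{booker}, Booker enlarged the Selberg class \cite{selberg} by
taking the explicit formula as the defining property of an $L$-function.
\begin{definition}
An \emph{$L$-datum} $F=(f,K,m)$ consists of functions $f:\Z_{>0}\to\C$,
$K:\R_{>0}\to\C$ and $m:\C\to\R$ subject to the following conditions.
\begin{itemize}
\item[(A1)] The value $f(1)$ is real, and for all $k,\eps>0$ we have
$f(n)\log^kn\ll_k1$ and $\sum_{n\le x}|f(n)|^2\ll_\eps x^\eps$.
\item[(A2)] The function $xK(x)$ is the restriction of a Schwartz
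function on $\R$ that is real at $0$.
\item[(A3)] The support of $m$ is a discrete subset of a horizontal
strip, $\sum_{|\Re(z)|\le T}|m(z)|$ grows at most polynomially in $T$,
and $m(z)\in\Z$ with finitely many exceptions.
\item[(A4)] If $g\in C_c^\infty(\R)$ and $h(z)=\int_\R g(x)e^{ixz}\,dx$
is real on $\R$, then
$$
\sum_zm(z)h(z)=2\Re\left[\int_0^\infty K(x)(g(0)-g(x))\,dx
-\sum_{n=1}^\infty f(n)g(\log n)\right].
$$
\end{itemize}
Its \emph{degree} is $d_F=2\lim_{x\to0^+}xK(x)$, its \emph{analytic
conductor} is $Q_F=e^{-2f(1)}$, and its \emph{$L$-function} is
$$
L_F(s)=\sum_{n=1}^\infty a_F(n)n^{-s}
=\exp\biggl(\sum_{n=2}^\infty\frac{f(n)}{\log n}n^{\frac12-s}\biggr).
$$
It is \emph{positive} if $m(z)\ge0$ for all but finitely many $z$.
\end{definition}

The positive $L$-data form a monoid $\LL^+$ under addition, and
$\LL_d^+$ denotes the set of those of degree $d$. Booker's converse
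theorem determines $\LL_d^+$ for $d<\frac53$, following the work of
Conrey--Ghosh \cite{cg} and Kaczorowski--Perelli \cite{kp1,kp5} on the
Selberg class. Oliver \cite{oliver} has recently covered the remaining
degrees below $2$, by adapting \cite{kp7}.
\begin{theorem}[Booker, Oliver]\label{thm:known}
If $F\in\LL_d^+$ and $d<2$, then either $F=0$, or $d=1$ and
$L_F(s)=L(s+it,\chi)$ with $\chi$ a primitive Dirichlet character and
$t\in\R$.
\end{theorem}

The applications to zeros of automorphic $L$-functions in
\cite{booker,oliver} rely largely on the emptiness of $\LL_d^+$ for
non-integral $d$, and the degree conjecture for the Selberg class suggests
that this should persist for $d>2$. In this paper we ask how far such a
theorem can extend.

\subsection{Main results}
Our first result shows that it fails before the degree reaches $3$.
\begin{theorem}[Existence]\label{thm:main}
Let $d\ge\frac{13}5$ be real. For every sufficiently large real number $Q$
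there is an $F=(f,K,m)\in\LL_d^+$ with $Q_F=Q$. Moreover, $m$ takes values
in $\Z_{\ge0}$,
\begin{equation}\label{eq:K}
K(x)=\frac{e^{-3x/(2d)}}{1-e^{-2x/d}},
\end{equation}
and $\sum_n|f(n)|^2n^\delta<\infty$ for some $\delta>0$.
\end{theorem}

The number $\frac{13}5$ comes from sieve theory. The construction applies
to any $d>2$, provided that few short intervals are deficient in almost
primes. Let $\omega(n)$ be the number of distinct prime factors of $n$.
Given $\theta\in(0,1)$ and $C\ge3$, put
$$
\EE_j(X)=\Bigl\{x\in[X,2X]:
\#\{n\in(x,x+X^\theta]:\omega(n)\le j\}<X^\theta(\log X)^{-C}\Bigr\},
$$
and write $|\EE_j(X)|$ for its Lebesgue measure.
\begin{theorem}[Criterion]\label{thm:criterion}
Let $d>2$, $0<\theta<1-\frac2d$ and $C\ge3$. Suppose that for each
$j\ge3$ we have
\begin{equation}\label{eq:criterion}
|\EE_{j-1}(X)|\ll_jX^{1-\eta_j}
\quad\text{for some }\eta_j>\frac{j-d}{d(j-2)}.
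\end{equation}
Then the conclusions of Theorem~\ref{thm:main} hold for $d$. If
$\EE_1(X)$ is empty for all large $X$, then we may also arrange that
$\log L_F(s)$ is supported on prime powers.
\end{theorem}

\subsection{Applications}
The criterion shows that, subject to a standard conjecture on primes,
Theorem~\ref{thm:known} already excludes every degree that can be excluded.
\begin{corollary}\label{cor:all}
Let $d>2$. If $|\EE_2(X)|\ll X^{1-1/d}$ for some $\theta<1-\frac2d$ and
$C\ge3$, then the conclusions of Theorem~\ref{thm:main} hold for $d$.
In particular, if consecutive primes satisfy
$p_{n+1}-p_n\ll(\log p_n)^A$ for some $A>0$, as conjectured by
Cram\'er \cite{cramer} with $A=2$, then
$$
\{d\in\R:\LL_d^+\ne\emptyset\}=\{0,1\}\cup[2,\infty),
$$
and each of these degrees is attained by an $L$-datum with an Euler
product.
\end{corollary}
\begin{proof}
For $j\ge3$ we have $\EE_{j-1}(X)\subseteq\EE_2(X)$ and
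$\frac{j-d}{d(j-2)}<\frac1d$, which gives the first claim. Under the
hypothesis on prime gaps, $\EE_1(X)$ is empty for any fixed $\theta$,
$C=A+3$ and large $X$. Thus every $d>2$ occurs. The degrees $0,1,2$ come
from powers of $\zeta(s)$, and Theorem~\ref{thm:known} rules out the rest.
\end{proof}

Call a non-zero $F\in\LL^+$ \emph{primitive} if it is not the sum of two
non-zero elements of $\LL^+$.
\begin{corollary}
For each $d\in[\frac{13}5,3)$ there is a continuum of primitive
$F\in\LL_d^+$ with $\sum_p|a_F(p)|^2/p<\infty$. In particular, the
analogue for $\LL^+$ of Selberg's orthogonality conjecture is false.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:known}, a sum of two non-zero positive $L$-data has
degree $2$ or degree at least $3$. Hence the $L$-data of
Theorem~\ref{thm:main} are primitive in this range. The sum converges
since $a_F(p)=f(p)\sqrt p/\log p$.
\end{proof}

\subsection{Concluding remarks}
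\begin{remarks}\hspace{1mm}
\begin{enumerate}
\item
A functional equation of degree $d$ amounts to the self-duality, under the
Fourier transform, of a measure on a dilate of $\{\pm n^{1/d}\}$; for this
classical point of view see \cite{km}. Kulikov, Nazarov and Sodin
\cite{kns}, following Radchenko and Viazovska \cite{rv}, showed that sets
denser than $\{\pm\sqrt n\}$ carry many measures with discrete Fourier
transform. Their work is the closest antecedent of ours, and the linear
part of our argument is a dual form of their use of the Poincar\'e
inequality. In degree $2$, the abundance of solutions for large conductor
goes back to Hecke \cite{hecke}. Linear methods do not give axiom (A1),
which constrains the \emph{logarithm} of the Dirichlet series.
\item
To obtain (A1) we build $L_F$ as a product. Roughly speaking, the
functional equation prescribes the sums of the coefficients over intervals
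of length $n^{1-2/d}$. Where possible we meet this requirement with a
factor $\exp(D)$, where $D$ is supported on integers with at most two
prime factors. On the remaining intervals a factor $1+D$ would do if they
had density $n^{-1/d-\eps}$. However, a variance estimate gives at best the
density $n^{-(1-2/d)}$, which is small enough only for $d>3$. To pass below
$3$ we use factors $(1+D/R)^R$, and balance the size of $R$ against the
number of prime factors. This leads to \eqref{eq:criterion}.
\item
We have not been able to treat $2<d<\frac{13}5$ unconditionally. As
$d\to2$, \eqref{eq:criterion} asks for a saving of nearly $X^{1/2}$ in
intervals of length $X^\theta$ with $\theta\to0$, which is far beyond the
methods of \S\ref{sec:sieve}. We also do not prove the Ramanujan bound for
our examples, and we say nothing about the structure of $\LL_2^+$. For
$2<d\le3$, the Euler products in Corollary~\ref{cor:all} satisfy all of
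Selberg's axioms apart from, possibly, the Ramanujan bound.
\end{enumerate}
\end{remarks}

\section{Basic properties}
All arithmetic functions and measures below are real. Products, powers,
exponentials and logarithms of arithmetic functions refer to Dirichlet
convolution, $1$ denotes its identity, and $\|A\|_p$ is the $\ell^p$-norm.
We write $e(x)=e^{2\pi ix}$ and $\widehat\nu(\xi)=\int e(-u\xi)\,d\nu(u)$,
and we identify a function $v$ with the measure $v(u)\,du$. For a finite
measure $\nu$ on $[0,\infty)$, let
$$
S\nu(\xi)=2\int_0^\infty\sin(2\pi u\xi)\,d\nu(u).
$$
Then $|S\nu|\le2|\widehat\nu|$, and $S$ is an involution on odd Schwartz
functions. Given $d>2$ and $q\ge1$, we put
$$
\lambda(x)=\Bigl(\frac xq\Bigr)^{1/d}
\quad\text{and}\quad
\mu[A]=\sum_{n=1}^\infty A(n)\lambda(n)^{\frac12}\delta_{\lambda(n)}.
$$

\begin{proposition}[Self-dual measures give $L$-data]\label{prop:datum}
Let $A=\exp(B)$, where $B(1)=0$ and $\sum_nB(n)^2n^{2\delta}<\infty$ for
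some $\delta>0$. Suppose that
\begin{equation}\label{eq:selfdual}
\int\varphi\,d\mu[A]=\int S\varphi\,d\mu[A]
\quad\text{for every odd Schwartz function }\varphi.
\end{equation}
Then there is an $F=(f,K,m)\in\LL_d^+$ such that $f(n)=B(n)\log n$ for
$n\ge2$, $K$ is given by \eqref{eq:K}, $m$ takes values in $\Z_{\ge0}$,
and $Q_F/q^2$ depends only on $d$.
\end{proposition}
\begin{proof}
By Cauchy--Schwarz, $\sum|B(n)|n^{-1/2}<\infty$. Hence
$L(s)=\sum A(n)n^{1/2-s}$ converges absolutely and does not vanish for
$\Re(s)\ge1$, and $\mu[A]$ is tempered. The transform of $ue^{-\pi yu^2}$
is $y^{-3/2}ue^{-\pi u^2/y}$, so by \eqref{eq:selfdual} the function
$$
\Theta(y)=y^{\frac34}\sum_{n=1}^\infty
A(n)\lambda(n)^{\frac32}e^{-\pi\lambda(n)^2y}
$$
satisfies $\Theta(y)=\Theta(1/y)$. It decays exponentially as $y\to\infty$.
Therefore $\Lambda(\frac12+z)=\int_0^\infty\Theta(y)y^{dz/2}\frac{dy}y$ is
an even entire function of finite order, real on $\R$. Integrating term by
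term for $\Re(s)\ge1$, we get
$$
\Lambda(s)=\gamma(s)L(s),\quad\text{where}\quad
\gamma(s)=q^{s-\frac12}\Gamma_\R\bigl(d(s-\tfrac12)+\tfrac32\bigr)
$$
and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. Thus all zeros of $\Lambda$ lie
in the strip $0<\Re(s)<1$.

Set $m(z)=\ord_{s=\frac12+iz}\Lambda(s)$ and
$f(1)=-\frac{\gamma'}\gamma(\frac12)$. Then (A1)--(A3) hold, $d_F=d$, and
$Q_F$ is as claimed. By Gauss's integral for $\Gamma'/\Gamma$,
$$
\frac{\Lambda'}\Lambda\bigl(\tfrac12+z\bigr)
=\int_0^\infty K(x)(1-e^{-zx})\,dx-\sum_{n=1}^\infty f(n)n^{-z}
\quad\text{for }\Re(z)=1.
$$
Axiom (A4) follows in the usual way, on integrating
$h(-iz)\frac{\Lambda'}\Lambda(\frac12+z)$ around the strip $|\Re(z)|\le1$
and applying the functional equation on its left edge.
\end{proof}

\subsection{Lemmas}
For a finite measure $\nu$ on $\R$ and $T>0$, define the norm
$$
[\nu]_T=\biggl(T\sum_{k\in\Z}
|\nu|\bigl(\bigl[\tfrac kT,\tfrac{k+1}T\bigr)\bigr)^2\biggr)^{\frac12}.
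$$
If $\nu$ is carried by disjoint intervals $I$ of length $\gg1/T$, then each
$[\frac kT,\frac{k+1}T)$ meets $O(1)$ of them, so that
\begin{equation}\label{eq:cells}
[\nu]_T^2\ll T\sum_I|\nu|(I)^2.
\end{equation}
In particular, translation changes $[\nu]_T$ by at most a bounded factor.
By Cauchy--Schwarz, $[\nu]_{T'}\ll[\nu]_T$ for $T'\le T$. Plancherel's
theorem, applied to the convolution of $\nu$ with the indicator function of
$[0,\frac1{2T}]$, gives Gallagher's inequality \cite{gallagher}
\begin{equation}\label{eq:gallagher}
\int_{-T}^T|\widehat\nu(\xi)|^2\,d\xi\ll[\nu]_T^2.
\end{equation}

\begin{lemma}\label{lem:balanced}
Let $\nu$ be a finite measure carried by finitely many disjoint intervals
$I\subseteq[0,\infty)$ of length $\asymp1/T$, with $\nu(I)=0$ for each $I$.
Put $Z^2=T\sum_I|\nu|(I)^2$. Then for $V>0$,
$$
\|S\nu\|_{L^2[0,V]}\ll Z\min\bigl(V/T,\sqrt{V/T}\bigr).
$$
\end{lemma}
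\begin{proof}
For $V\ge T$, use \eqref{eq:gallagher} and \eqref{eq:cells} with $V$ in
place of $T$. For $V\le T$, let $G(u)=\nu((-\infty,u])$. It vanishes almost
everywhere outside the intervals and is bounded by $|\nu|(I)$ on $I$, so
$\|G\|_{L^2}\ll Z/T$. Since $\widehat\nu(\xi)=2\pi i\xi\widehat G(\xi)$,
the bound follows from Plancherel's theorem.
\end{proof}

For a finitely supported arithmetic function $A$, we write $[A]_T$ for the
norm of the measure $\sum A(n)\delta_{\log n}$. For $T\ge1$ we have
\begin{equation}\label{eq:mean}
[AB]_T\ll[A]_T\|B\|_1,\qquad
[A]_T^2\ll(T+Y)\|A\|_2^2\quad\text{if $A$ is supported on }[1,Y].
\end{equation}
The first bound is the triangle inequality. The second holds because an
interval of length $1/T$ contains $\log n$ for only $O(1+Y/T)$ integers
$n\le Y$. Also, $\|A\|_2^2$ is the mean value of $|\sum A(n)n^{-it}|^2$
over $t\in\R$, so H\"older's inequality gives
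\begin{equation}\label{eq:holder}
\Bigl\|\prod_iA_i\Bigr\|_2\le\prod_i\|A_i^{p_i}\|_2^{1/p_i}
\quad\text{for }p_i\in\Z_{>0}\text{ with }\sum_i\frac1{p_i}\le1.
\end{equation}
The next lemma is an elementary form of hypercontractivity
(cf.\ \cite{bonami}).
\begin{lemma}\label{lem:moments}
Let $N\ge2$, and let $D$ be supported on integers $n\le2N$ with
$\omega(n)\le j$. There is a constant $c$, depending only on $j$, such that
$$
\|D^r\|_2\le(cr\log N)^{jr/2}\|D\|_2^r\quad\text{for all }r\ge1.
$$
\end{lemma}
\begin{proof}
Suppose that $n=n_1\cdots n_r$, with each $n_i$ in the support of $D$. Then
$\omega(n)\le jr$, and $n_i$ is a product of $j$ numbers, each of which is
$1$ or a power not exceeding $2N$ of a prime dividing $n$. Hence a given
$n$ has at most $(1+jr\log_2(2N))^{jr}$ such factorizations. Now apply
Cauchy--Schwarz to $D^r(n)$ and sum over $n$.
\end{proof}

Finally, we quote the weighted linear sieve of Greaves
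\cite[Chapter~5]{greaves}. Put $g_2=1.9$, $g_3=2.9$ and $g_j=j-0.2$ for
$j\ge4$.
\begin{lemma}[Greaves]\label{lem:greaves}
Fix $j\ge2$, $\rho\in(1/g_j,1)$ and $\eps>0$. Let $a(n)\ge0$ be supported
on $n\le3X$, and suppose that
\begin{equation}\label{eq:level}
\sum_{l\le X^\rho}\biggl|\sum_{l\mid n}a(n)-\frac1l\biggr|\ll X^{-\eps}.
\end{equation}
Then $\sum_{\omega(n)\le j}a(n)\gg(\log X)^{-2}$ for all large $X$,
uniformly in $a$.
\end{lemma}
\noindent
Greaves's constants are slightly better than our $g_j$. He works with
finite sequences of integers, and the form above follows on taking $n$ with
multiplicity $\lfloor X^3a(n)\rfloor$. If $a(n)=X^{-\theta}$ on
$(x,x+X^\theta]$ and $a(n)=0$ elsewhere, then \eqref{eq:level} holds for
every $\rho<\theta$. Hence
\begin{equation}\label{eq:empty}
\EE_j(X)=\emptyset\quad\text{if $\theta g_j>1$ and $X$ is large.}
\end{equation}

\section{Proof of Theorem~\ref{thm:criterion}}
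To each $v$ in a certain ball of functions on $[0,\infty)$ we will attach
an arithmetic function $A=\exp(B)$, whose part linear in $v$ is a
discretization of $v$. We then solve \eqref{eq:selfdual} for $v$ by a fixed
point argument.

\subsection{Parameters}
By \eqref{eq:empty}, we may fix $J\ge3$ such that $\EE_J(X)=\emptyset$ for
large $X$. We may assume that $\eta_j\ge0$, and we put $\eta_1=\eta_2=0$.
Let $\tau=2/d$, and define $\kappa>0$ by $(1+\kappa)\tau=1-\theta$. The
inequality for $\eta_j$ in \eqref{eq:criterion} is equivalent to
$(\frac1d-\eta_j)(\frac jd-1)<(1-\tau)\eta_j$. Hence we may fix $\delta>0$
so small that $\beta=\frac1{2d}+\delta$ satisfies $\beta+\delta<\frac1d$
and
\begin{equation}\label{eq:delta}
\Bigl(\beta+\delta-\frac{\eta_j}2\Bigr)\Bigl(\frac jd-1\Bigr)
\le(1-\tau)\frac{\eta_j}2\quad\text{for }3\le j\le J.
\end{equation}
In sums over $V$, the variable runs through $1,2,4,8,\ldots$. Set
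$$
b=2C+6J+8,\qquad c_0=2\sum_VV^{-\delta},\qquad u_0=(2c_0)^{-2}.
$$
Implied constants may depend on all of these parameters. We let $q$ be any
real number that is sufficiently large in terms of them; implied constants
do not depend on $q$.

Define the weights
$$
W(N)=N^\beta(\log N)^{-b}\quad\text{and}\quad w(V)=W(qV^d).
$$
Since $\frac12+2\delta<d\beta<1-\delta$ and $q$ is large, we have
\begin{equation}\label{eq:w}
(V/T)^{\frac12+\delta}\le\frac{w(V)}{w(T)}\le(V/T)^{1-\delta}
\quad\text{for all real }V\ge T\ge1.
\end{equation}
For real $v\in L^2_{\mathrm{loc}}[0,\infty)$, put
$$
\|v\|=\sum_V\frac{\|v\|_{L^2[0,V]}}{w(V)},
\qquad\BB=\{v:\|v\|\le1\}.
$$
By \eqref{eq:w}, in the situation of Lemma~\ref{lem:balanced} with $T\ge1$
we have
\begin{equation}\label{eq:balanced}
\|S\nu\|\ll Z/w(T).
\end{equation}
All estimates below are uniform for $v\in\BB$.

\subsection{The Dirichlet series}
Let $N$ run through the numbers $2^kN_0$ for $k\ge0$, where $N_0=u_0^dq$.
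The intervals $\Omega_N=\lambda((N,2N])$ partition $(u_0,\infty)$. Define
$\alpha_N$ by $\|v\|_{L^2(\Omega_N)}=\alpha_NW(N)$. The least
$V\in\{1,2,4,\ldots\}$ with $\Omega_N\subseteq[0,V]$ satisfies
$qV^d\asymp N$, so
\begin{equation}\label{eq:alpha}
\sum_N\alpha_N\ll1.
\end{equation}

Divide $(N,2N]$ into half-open intervals $I$ of equal length between
$2N^\theta$ and $4N^\theta$, which we call \emph{cells}. The \emph{type} of
$I$ is the least $j\ge1$ for which $\{n\in I:\omega(n)\le j\}$ has at least
$N^\theta(\log N)^{-C}$ elements, and we denote this set by $I^*$. If
$I=(y,y']$ has type greater than $j$, then
$[y,y+N^\theta]\subseteq\EE_j(N)$. Hence every type is at most $J$, and
there are $O(N^{1-\theta-\eta_j})$ cells of type $j$. For $1\le j\le J$,
define
$$
D_{N,j}(n)=\frac{\lambda(n)^{-1/2}}{\#I^*}\int_{\lambda(I)}v(u)\,du
\quad\text{if $n\in I^*$ for a cell $I\subseteq(N,2N]$ of type $j$,}
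$$
and $D_{N,j}(n)=0$ otherwise. The interval $\lambda(I)$ has length
$\asymp\lambda(N)N^{\theta-1}$, so
$$
\sum_{n\in I}|D_{N,j}(n)|\ll N^{(\theta-1)/2}\|v\|_{L^2(\lambda(I))},
$$
and the terms with $n\in I^*$ are of comparable size. Summing over the
cells, with the help of \eqref{eq:cells} and Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:D}
\begin{gathered}
{}[D_{N,j}]_{N^{1-\theta}}\ll\alpha_NW(N),\qquad
\|D_{N,j}\|_1\ll N^{-\eta_j/2}W(N),\\
\|D_{N,j}\|_2\ll N^{-1/2}(\log N)^{C/2}W(N).
\end{gathered}
\end{equation}

We abbreviate a pair $(N,j)$ to $i$, and write $N_i=N$ and
$\ell_i=\log N$. Put
$$
\Phi_i=\begin{cases}
\exp(D_i)&\text{if }j\le2,\\
(1+D_i/R_i)^{R_i}&\text{if }j\ge3,
\end{cases}
\qquad
R_i=\begin{cases}
\infty&\text{if }j\le2,\\
\lceil N^{\beta+\delta-\eta_j/2}\rceil&\text{if }j\ge3.
\end{cases}
$$
We have
\begin{equation}\label{eq:R}
r^{\frac jd-1}\ll N^{(1-\tau)\eta_j/2}\quad\text{for }1\le r\le R_i.
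\end{equation}
Indeed, this is trivial if $j\le d$ or $R_i=1$, and otherwise it follows
from \eqref{eq:delta}. Now let
$$
A=\prod_i\Phi_i=\exp(B),\quad\text{where}\quad B=\sum_i\log\Phi_i.
$$
Each value of $A$ or $B$ involves only finitely many $i$. If
$\EE_1(X)=\emptyset$ for large $X$, then all cells have type $1$, and $B$
is supported on prime powers.

\begin{lemma}\label{lem:A1}
We have $\sum_nB(n)^2n^{2\delta}<\infty$.
\end{lemma}
\begin{proof}
Let a tilde denote pointwise multiplication by $n^\delta$, which respects
convolution. If $j\ge3$ then $\|\widetilde D_i\|_1\le R_i/2$, by
\eqref{eq:D} and since $q$ is large. Expanding the logarithm and using
Young's inequality, we get
$$
\|R_i\log(1+\widetilde D_i/R_i)\|_2
\le\sum_{r=1}^\infty2^{1-r}\|\widetilde D_i\|_2=2\|\widetilde D_i\|_2.
$$
Hence $\|\widetilde B\|_2\le2\sum_i\|\widetilde D_i\|_2
\ll\sum_NN^{\beta+\delta-1/2}$, which is finite because
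$\beta+\delta<\frac12$.
\end{proof}

\subsection{The non-linear terms}
Let $\rr=(r_i)$ run through the finitely supported families of integers
with $0\le r_i\le R_i$, and write
$$
|\rr|=\sum_ir_i,\qquad D^\rr=\prod_iD_i^{r_i},\qquad
M_\rr=\prod_iN_i^{r_i}.
$$
Then $D^\rr$ is supported on $[M_\rr,2^{|\rr|}M_\rr]$, and
$A=\sum_\rr c_\rr D^\rr$, where $0\le c_\rr\le\prod_i1/r_i!$ and $c_\rr=1$
for $|\rr|\le1$. The following is our main estimate.
\begin{lemma}\label{lem:nonlinear}
We have
$$
\sum_{|\rr|\ge2}2^{|\rr|}c_\rr\frac{[D^\rr]_{M_\rr^\tau}}{W(M_\rr)}
\ll\frac1{\log q}.
$$
\end{lemma}
\begin{proof}
Since $q$ is large, every $\ell_i$ exceeds any given constant. Also
$\sum_i\ell_i^{-2}\ll1/\log q$, so that
\begin{equation}\label{eq:sum}
\sum_{\rr\ne0}\prod_i(2\ell_i^{-2})^{r_i}\ll\frac1{\log q}.
\end{equation}
Fix $\rr$ with $|\rr|\ge2$ and write $M=M_\rr$. List the $|\rr|$ factors of
$D^\rr$ in decreasing order of $N_i$, and let $i_1$ and $i_2$ be the
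indices of the first two, which may be equal.

Suppose first that $M\le N_{i_1}^{1+\kappa}$, so that
$M^\tau\le N_{i_1}^{1-\theta}$. Write $D^\rr=D_{i_1}D^{\rr'}$, where
$\rr'\ne0$. By \eqref{eq:D} we have $\|D_i\|_1\le N_i^\beta\ell_i^{-2}$,
and thus \eqref{eq:mean} gives
$$
[D^\rr]_{M^\tau}\ll\alpha_{N_{i_1}}W(N_{i_1})
\prod_i(N_i^\beta\ell_i^{-2})^{r_i'}
\ll\alpha_{N_{i_1}}W(M)\prod_i\ell_i^{-2r_i'}.
$$
Summing over $i_1$ and $\rr'$ by \eqref{eq:alpha} and \eqref{eq:sum}, we
see that these terms contribute $O(1/\log q)$.

Now suppose that $M>N_{i_1}^{1+\kappa}$. Then
$\log M\ll\log(M/N_{i_1})\le|\rr|\ell_{i_2}$, and therefore
\begin{equation}\label{eq:logM}
(\log M)^b\ll|\rr|^b(\ell_{i_1}\ell_{i_2})^{b/2}
\le\prod_i\ell_i^{(b/2+1)r_i}.
\end{equation}
Write $r_i=k_i+t_i$, where $k_i=\lfloor(1-\tau)r_i\rfloor$. We estimate
$k_i$ copies of $D_i$ in $\ell^1$ and the other $t_i$ in $\ell^2$. Since
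$t_i\ge\tau r_i$, we have $M^\tau\le\prod_i(2N_i)^{t_i}$, so by
\eqref{eq:mean},
$$
[D^\rr]_{M^\tau}\ll\Bigl\|\prod_iD_i^{t_i}\Bigr\|_2
\prod_i(2N_i)^{t_i/2}\|D_i\|_1^{k_i}.
$$
We apply \eqref{eq:holder} with $p_i=\lceil\ell_i^2\rceil$, followed by
Lemma~\ref{lem:moments}. This bounds $c_\rr[D^\rr]_{M^\tau}$ by a constant
times a product over those $i=(N,j)$ with $r_i\ge1$. Dropping the subscript
$i$, the general factor is
$$
\frac{\|D\|_1^k}{r!}\Bigl((2N)^{\frac12}(cpt\ell)^{\frac j2}\|D\|_2\Bigr)^t
\le\bigl(\ell^{C+2J+1}W(N)\bigr)^r\,\Xi,
\quad\text{where}\quad\Xi=r^{\frac{jt}2-r}N^{-\eta_jk/2}.
$$
Here we have used \eqref{eq:D} and the bounds $cp\ell\le\ell^4$, $t\le r$
and $r!\ge(r/e)^r$.

We claim that $\Xi\le\ell^{Jr}$. This is clear if $r\le\ell$. If $r>\ell$
then $N<e^r$. Since $t<\tau r+1$ and $k>(1-\tau)r-1$, \eqref{eq:R} yields
$$
\Xi\le\Bigl(r^{\frac jd-1}N^{-(1-\tau)\eta_j/2}\Bigr)^r
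r^{\frac j2}N^{\eta_j/2}\le e^{O(r)}\le\ell^r,
$$
which proves the claim. Combining this with \eqref{eq:logM} and recalling
the value of $b$, we find that
$$
c_\rr\frac{[D^\rr]_{M^\tau}}{W(M)}
\ll(\log M)^b\prod_i\ell_i^{(C+3J+1-b)r_i}\ll\prod_i\ell_i^{-2r_i}.
$$
By \eqref{eq:sum}, these terms also contribute $O(1/\log q)$.
\end{proof}

\subsection{The fixed point}
We subtract a function from each term of $\mu[A]$, chosen so that the
remainder has a small transform.

For the constant term, let $\nu_0=\mu[1]-v\mathbf1_{[0,u_0]}$. Its total
variation is at most $1+u_0^{1/2}w(1)$, and $|S\nu_0|$ is at most twice
that. By \eqref{eq:w},
\begin{equation}\label{eq:nu0}
\|S\nu_0\|\le c_0\frac{1+u_0^{1/2}w(1)}{w(1)}=\frac12+\frac{c_0}{W(q)}.
\end{equation}

For the linear terms, let
$\nu_N=\sum_j\mu[D_{N,j}]-v\mathbf1_{\Omega_N}$. For every cell
$I\subseteq(N,2N]$ we have $\nu_N(\lambda(I))=0$ and
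$|\nu_N|(\lambda(I))\le2\int_{\lambda(I)}|v|$. Thus
Lemma~\ref{lem:balanced} applies with $T=N^{1-\theta}/\lambda(N)\ge1$ and
$Z\ll W(N)$. As $qT^d\ge N^{d(1-\theta)-1}=N^{1+2\kappa}$,
\eqref{eq:balanced} gives
\begin{equation}\label{eq:nuN}
\|S\nu_N\|\ll N^{-2\kappa\beta}.
\end{equation}

For $|\rr|\ge2$, put $U=U_\rr=\lambda(M_\rr)$. Then $U\ge\lambda(N_0^2)\ge2$
and $w(U)=W(M_\rr)$, and $\mu[D^\rr]$ is supported on $[U,2^{|\rr|}U]$. In
this range, an interval of length $U^{-2}$ in the variable $\log n$
corresponds to one of length $\gg1/U$ in the variable $\lambda(n)$. Since
$U^2\le M_\rr^\tau$, it follows from \eqref{eq:cells} that
$$
Z_\rr:=\bigl[\mu[D^\rr]\bigr]_U\ll2^{|\rr|}[D^\rr]_{U^2}
\ll2^{|\rr|}[D^\rr]_{M_\rr^\tau}.
$$
Let $\psi_\rr$ be the function that is constant on each interval
$[\frac kU,\frac{k+1}U)$ and has the same integral there as $\mu[D^\rr]$,
and let $\nu_\rr=\mu[D^\rr]-\psi_\rr$. Then $\psi_\rr$ vanishes on
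$[0,U/2]$ and $\|\psi_\rr\|_{L^2}\le Z_\rr$, while Lemma~\ref{lem:balanced}
applies to $\nu_\rr$ with $T=U$ and $Z\le2Z_\rr$. By \eqref{eq:w},
\eqref{eq:balanced} and Lemma~\ref{lem:nonlinear},
\begin{equation}\label{eq:nur}
\sum_{|\rr|\ge2}c_\rr\bigl(\|S\nu_\rr\|+\|\psi_\rr\|\bigr)
\ll\sum_{|\rr|\ge2}\frac{c_\rr Z_\rr}{w(U_\rr)}\ll\frac1{\log q}.
\end{equation}

Now define
\begin{equation}\label{eq:T}
\TT v=S\nu_0+\sum_NS\nu_N+\sum_{|\rr|\ge2}c_\rr(S\nu_\rr-\psi_\rr).
\end{equation}
By \eqref{eq:nu0}--\eqref{eq:nur}, $\TT$ maps $\BB$ into itself when $q$ is
large. Give $\BB$ the topology defined by the functionals
$v\mapsto\int v\varphi$, for $\varphi\in L^2$ of compact support. The norm
is lower semicontinuous, so $\BB$ embeds as a closed subset of a product of
weakly compact balls in the spaces $L^2[0,V]$. Hence $\BB$ is compact and
convex.

To see that $\TT$ is continuous, fix $\varphi\in L^2$ supported on $[0,V]$.
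The integral of $\varphi$ against any one term of \eqref{eq:T} is a
polynomial in finitely many of the above functionals of $v$. It therefore
suffices to show that the series converges in $L^2[0,V]$ uniformly on
$\BB$. For the sum over $N$ this follows from \eqref{eq:nuN}. Given $Y>2V$,
only finitely many $\rr$ have $U_\rr\le Y$. For the others, $\psi_\rr$
vanishes on $[0,V]$, and Lemma~\ref{lem:balanced} and \eqref{eq:w} give
$$
\|S\nu_\rr\|_{L^2[0,V]}\ll\frac{VZ_\rr}{U_\rr}
\le Vw(1)Y^{-\delta}\frac{Z_\rr}{w(U_\rr)}.
$$
By \eqref{eq:nur}, their total contribution tends to $0$ uniformly as
$Y\to\infty$.

The Schauder--Tychonoff theorem now provides a $v\in\BB$ with $\TT v=v$.
For this $v$, put
$$
\psi=\sum_{|\rr|\ge2}c_\rr\psi_\rr\quad\text{and}\quad
\nu=\nu_0+\sum_N\nu_N+\sum_{|\rr|\ge2}c_\rr\nu_\rr,
$$
so that $\mu[A]=v+\psi+\nu$. These sums are locally finite. The total
variations on $[0,V]$ of their terms add up to at most a polynomial in $V$,
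since $v\in\BB$ and
$\sum_\rr c_\rr\|D^\rr\|_1M_\rr^{-\beta}\le\exp(\sum_i\ell_i^{-2})$.
Moreover, the series \eqref{eq:T} converges in norm. Hence we may integrate
the equation $\TT v=v$ term by term against an odd Schwartz function
$\varphi$, obtaining $\int(v+\psi)\varphi=\int S\varphi\,d\nu$. Therefore
$$
\int\varphi\,d\mu[A]=\int(\varphi+S\varphi)\,d\nu.
$$
The right-hand side is unchanged when $\varphi$ is replaced by $S\varphi$,
so \eqref{eq:selfdual} holds. By Lemma~\ref{lem:A1} and
Proposition~\ref{prop:datum}, we obtain the required $L$-datum. As $q$ was
any large real number, every large analytic conductor occurs. This proves
Theorem~\ref{thm:criterion}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:sieve}
It remains to verify \eqref{eq:criterion}. We do so by sieving the union of
the exceptional intervals. Mean square bounds for sieve remainders are the
usual tool for this purpose (see e.g.\ \cite{hb,matomaki}), but they save
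at most $X^\theta$, and we need more than that for $\EE_3$ and $\EE_4$. We
will use the theorem of Robert and Sargos \cite[Theorem~2]{rs}, with
exponent $-1$: for integers $Y\ge2$ and real $\Delta>0$,
\begin{equation}\label{eq:rs}
\#\Bigl\{l_1,\ldots,l_4\in(Y,2Y]:
\Bigl|\frac1{l_1}+\frac1{l_2}-\frac1{l_3}-\frac1{l_4}\Bigr|
\le\frac\Delta Y\Bigr\}\ll_\eps Y^\eps(Y^2+\Delta Y^4).
\end{equation}
We combine this with the familiar device of raising a short Dirichlet
polynomial to a high power, as in \cite{mr}.

Fix a smooth function $\phi\ge0$ with compact support in $(0,1)$ and
integral $1$, and write $H=X^\theta$.
\begin{lemma}\label{lem:level}
Fix $\eta,\rho\in(0,1)$ satisfying one of the following:
\begin{itemize}
\item[(i)] $\eta+\max(0,2\rho-1)<\theta$;
\item[(ii)] $2\rho\le1-\theta$ and
$\frac67\eta<\min\bigl(4\theta-2\rho,\,3\theta-\rho-\frac{1-\theta}7\bigr)$.
\end{itemize}
If $\EE\subseteq[X,2X]$ has measure at least $X^{1-\eta}$, then
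\eqref{eq:level} holds, for some fixed $\eps>0$, with
$$
a(y)=\frac1{|\EE|H}\int_\EE\phi\Bigl(\frac{y-x}H\Bigr)\,dx.
$$
\end{lemma}
\begin{proof}
The function $a$ is supported on $[X,3X]$ and satisfies
$$
\int a=1,\qquad0\le a\le X^{\eta-1},\qquad\int|a^{(k)}|\ll_kH^{-k}.
$$
By Poisson summation,
$\sum_{l\mid n}a(n)-\frac1l=\frac2l\Re\sum_{k\ge1}\widehat a(k/l)$. We
replace the absolute values in \eqref{eq:level} by signs $\epsilon_l$, and
split into dyadic ranges $l\in(Y,2Y]$ and $k\in[P,2P)$, where
$Y\le X^\rho$. Let $\eps>0$ be small. The ranges with $P>YX^\eps/H$ are
negligible, by the rapid decay of $\widehat a$. For the others it suffices
to save a fixed power of $X$ in
$$
\Sigma=\int a(y)\sum_{P\le k<2P}E(ky)\,dy,\quad\text{where}\quad
E(y)=\sum_{Y<l\le2Y}\frac{\epsilon_l}le\Bigl(-\frac yl\Bigr)
\quad\text{and}\quad|\epsilon_l|\le1.
$$

In case (i), Cauchy--Schwarz and \eqref{eq:gallagher} give
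\begin{align*}
|\Sigma|^2&\le X^{\eta-1}\int_0^{3X}\Bigl|\sum_kE(ky)\Bigr|^2\,dy\\
&\ll X^\eta Y^{-2}\,\#\{(k_1,k_2,l_1,l_2):|k_1l_2-k_2l_1|\le4Y^2/X\}.
\end{align*}
By the divisor bound, the number of quadruples is
$O(X^\eps PY(1+Y^2/X))$. Thus
$|\Sigma|^2\ll X^{\eta-\theta+2\eps}(1+X^{2\rho-1})$, which is enough.

In case (ii), put $a_P(y)=\frac1P\sum_{P\le k<2P}\frac1ka(y/k)$. This has
integral $1$ and is supported on $[PX,6PX]$, so by H\"older's inequality,
\begin{equation}\label{eq:sigma4}
|\Sigma|^4\le P^4\Bigl(\int a_P|E|\Bigr)^4
\le P^4\int a_P(y)^2\,dy\int_0^{6PX}|E(y)|^4\,dy.
\end{equation}
Applying \eqref{eq:gallagher} to $E^2$, and then \eqref{eq:rs} with
$\Delta=Y/(PX)$, we get
$$
\frac1{PX}\int_0^{6PX}|E(y)|^4\,dy
\ll X^\eps\Bigl(\frac1{Y^2}+\frac Y{PX}\Bigr).
$$
Next let $G(t)=\int a(y)y^{it}\,dy$ and
$Z(t)=\frac1P\sum_{P\le k<2P}k^{it}$, so that
$\int a_P(y)y^{it}\,dy=G(t)Z(t)$. Plancherel's theorem gives
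$\int_\R|G|^2=2\pi\int ya(y)^2\,dy\ll X^\eta$, and integration by parts
gives $G(t)\ll(1+|t|H/X)^{-1}$. By the mean value theorem for the Dirichlet
polynomial $Z^7$, we have $\int_\R|G|^2|Z|^{14}\ll X^\eps(1+X/(HP^7))$.
Hence, by Plancherel and H\"older,
\begin{align*}
PX\int a_P(y)^2\,dy\ll\int_\R|GZ|^2
&\le\Bigl(\int_\R|G|^2\Bigr)^{\frac67}
\Bigl(\int_\R|G|^2|Z|^{14}\Bigr)^{\frac17}\\
&\ll X^{\frac67\eta+\eps}\Bigl(1+\frac{(X/H)^{1/7}}P\Bigr).
\end{align*}
We substitute these bounds into \eqref{eq:sigma4}. The result increases
with $P$, so we may replace $P$ by $YX^\eps/H$. Since $Y^2\le X/H$, this
yields
$$
|\Sigma|^4\ll X^{\frac67\eta+6\eps}
\Bigl(\frac{Y^2}{H^4}+\frac{Y(X/H)^{1/7}}{H^3}\Bigr).
$$
By (ii), this is bounded by a negative power of $X$ when $\eps$ is small.
\end{proof}

Now take $C=3$ and $\theta=0.2305$. For $d\ge\frac{13}5$ we have
$\theta<\frac3{13}\le1-\frac2d$. Suppose that $\rho>1/g_j$ and that
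$(\eta,\rho)$ satisfies (i) or (ii). We claim that
$|\EE_j(X)|<X^{1-\eta}$ for all large $X$. Otherwise,
Lemmas~\ref{lem:level} and \ref{lem:greaves} with $\EE=\EE_j(X)$ would give
$\sum_{\omega(n)\le j}a(n)\gg(\log X)^{-2}$, whereas this sum is
$O((\log X)^{-3})$ by the definition of $\EE_j(X)$.

We apply the claim with the following values. The last column shows the
lower bound for $\eta_{j+1}$ required by \eqref{eq:criterion} when
$d=\frac{13}5$.
$$
\begin{array}{c|c|c|c|c}
j&\rho&\eta&\text{condition}&\text{required}\\\hline
2&0.53&0.16&\text{(i): }0.22<0.2305&2/13=0.1538\ldots\\
3&0.345&0.27&\text{(ii): }0.2314\ldots<\min(0.232,\,0.2365\ldots)
&7/26=0.2692\ldots\\
4&0.27&0.31&\text{(ii): }0.2657\ldots<\min(0.382,\,0.3115\ldots)
&4/13=0.3076\ldots
\end{array}
$$
In each row $\eta$ exceeds the required value, which decreases as $d$
increases. Finally, $\theta g_5>1$, so by \eqref{eq:empty}, $\EE_j(X)$ is
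empty for $j\ge5$ and large $X$. Thus \eqref{eq:criterion} holds for every
$d\ge\frac{13}5$, and Theorem~\ref{thm:main} follows from
Theorem~\ref{thm:criterion}.

\end{document}
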